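\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defnnonum}{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Local limit theorems and Weyl laws for quantum Gibbs states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local and ratio limit theorems for the energy of a quantum spin system. They hold at every temperature and on every graph of bounded degree, under a non-lattice condition. For a translation invariant interaction this condition says only that the dynamics is not periodic. In that case the density of energy levels grows like $e^{\beta u}$ on the unit scale at every interior energy density, including at phase transitions, and every such energy shell of fixed width is thermal. If correlations decay exponentially, the microcanonical and canonical states agree in norm on every box of vanishing volume fraction. For a spin chain we construct a twisted spectral triple which obeys a Weyl law, recovers the Gibbs state, and has noncommutative volume equal to the reciprocal of the mean entropy.
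\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the passage from commutative to noncommutative algebras in the spectral geometry of Gibbs states. Refining a construction of Christensen and Ivan \cite{CI} for AF algebras, Kesseb\"ohmer and Samuel \cite{KS} attached a spectral triple to each Gibbs measure on a subshift of finite type. Its noncommutative integral is the Gibbs measure divided by the entropy. Their proof counts eigenvalues by means of renewal theory, that is, by finding how Birkhoff sums are distributed in intervals of bounded length.

The noncommutative counterpart of a shift space with a Gibbs measure is a quantum spin system with a Gibbs state. Here two difficulties arise. First, the integral of an ordinary spectral triple is a trace \cite{C89,C}, whereas a Gibbs state is not. This is resolved by the following notion of Connes and Moscovici \cite{CM}.

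\begin{defnnonum}
A \textit{twisted spectral triple} consists of a unital $*$-algebra of operators on a Hilbert space, an automorphism $\sigma$ of the algebra with $\sigma(a^{*})=\sigma^{-1}(a)^{*}$, and a self-adjoint operator $D$ with compact resolvent, such that $Da-\sigma(a)D$ is bounded for each $a$ in the algebra.
\end{defnnonum}

The second difficulty is more serious. A Birkhoff sum becomes a Hamiltonian $H$, which is a sum of non-commuting terms over $n$ sites. One has to count its eigenvalues in an interval of fixed length, while the spectrum spreads over a length of order $n$. This is also a basic problem of statistical mechanics: the textbook derivation of the Gibbs state assumes that the density of levels near $E+u$ is proportional to $e^{\beta u}$ for bounded $u$. Our main purpose is to prove this.

\subsection{A brief history of local limit theorems for Gibbs states}

For independent summands, local and ratio limit theorems are classical, see Stone \cite{St}. Diaconis and Freedman \cite{DF} showed that conditioning on the sum is asymptotically invisible on $o(n)$ coordinates. For Gibbs measures on subshifts, the local limit theorem is due to Guivarc'h and Hardy \cite{GH} and the renewal theorem to Lalley \cite{La}. For classical lattice systems, Dobrushin and Tirozzi \cite{DT} proved that the central limit theorem implies the local one. Their argument conditions on a sublattice, an operation which is not available for non-commuting interactions.

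For quantum systems, central limit theorems go back to Goderis and Vets \cite{GV}. Brand\~ao and Cramer \cite{BC} give a Berry--Esseen bound under exponential decay of correlations, which resolves intervals of polylogarithmic length. Equivalence of the microcanonical and canonical states was proved for macroscopic energy shells in \cite{Li,MAMW}. On $\mathbb{Z}^{d}$ it was proved for blocks of roughly $n^{1/(d+1)}$ sites in \cite{BC}, and at high temperature for blocks of $o(n^{1/2})$ sites by Tasaki \cite{Ta}. Kuwahara and Saito \cite{KuS} treat very thin shells. In these works the shell either has growing width or is selected so as to carry a large Gibbs weight. We know of no earlier local limit theorem for general non-commuting interactions, even at high temperature.

Spectral triples which encode KMS states through heat traces are studied in \cite{GRU}, see also \cite{GGM}. For the relation between Weyl laws and Connes' integral we refer to \cite{Po}.

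\subsection{Main results}

Throughout, $H$ is a Hamiltonian of bounded degree which satisfies the non-lattice condition of Definition \ref{nonlattice}. Theorem \ref{decay} shows that, at every inverse temperature $\beta$ and for all $k$ and $T$,
\[
\frac{\lvert\Tr e^{-(\beta+it)H}\rvert}{\Tr e^{-\beta H}}\leq C(1+nt^{2})^{-k}\qquad(\lvert t\rvert\leq T).
\]
This yields a local limit theorem, Theorem \ref{LLT}, which contains the quantum analogue of the theorem of Dobrushin and Tirozzi.

Our principal result is Theorem \ref{ratio}. If $N$ counts eigenvalues and $I,J$ are fixed intervals, then
\[
\frac{N(E+I)}{N(E+J)}\longrightarrow\frac{\int_{I}e^{\beta u}\,du}{\int_{J}e^{\beta u}\,du}
\]
along \textit{every} sequence of energies $E$ which corresponds thermodynamically to $\beta$. In the translation invariant case, the microcanonical states of these shells accumulate only at KMS states. Neither decay of correlations nor uniqueness of the phase is assumed. When correlations do decay, Theorem \ref{ensembles} gives equivalence of ensembles for shells of any fixed width and boxes of $o(n)$ sites. The size $o(n)$ is already optimal for independent spins.

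Finally, Theorem \ref{weyl} carries the entropy formula of \cite{KS} over to quantum spin chains, in the stronger form of a Weyl law. We do not study Connes' metric for these triples.

The proofs rest on an integration by parts, in the spirit of Malliavin calculus. We construct almost commuting operators which annihilate the square root $\rho^{1/2}$ of the Gibbs density and have $e^{itH}\rho^{1/2}$ as an eigenvector with eigenvalue $t$. Quasi-local annihilators of $\rho^{1/2}$ are familiar from noncommutative Dirichlet forms \cite{Ci} and from quantum Gibbs samplers \cite{CKG}. What we add is the eigenvalue equation and its use. The logarithmic cutoff in the proof of Theorem \ref{ratio} is borrowed from Liouville theorems under quadratic volume growth \cite{CY}.

\subsection{Organization of paper}

Section \ref{prelim} fixes notation and discusses the non-lattice condition. The limit theorems are proved in Section \ref{limits}. In Section \ref{triples} we construct the twisted spectral triple and compute its noncommutative integral.

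\section{Weyl laws and quantum spin systems}\label{prelim}

\subsection{Weyl laws and the noncommutative integral}

We say that a twisted spectral triple with $D>0$ \textit{obeys a Weyl law} with limit $\varphi$ if $\varphi(1)>0$ and
\[
\lim_{\lambda\to\infty}\lambda^{-1}\Tr\bigl(a\,\one_{[0,\lambda]}(D)\bigr)=\varphi(a)
\]
for all $a$ in the algebra. The $k$-th eigenvalue of $D$ is then asymptotic to $k/\varphi(1)$, so the triple is $(1,+)$-summable with metric dimension one. A Dixmier trace of $aD^{-1}$ may be computed from the diagonal entries in an ordered eigenbasis of $D$ \cite[Chapter 11]{LSZ}. Summation by parts therefore shows that $aD^{-1}$ is measurable, with noncommutative integral $\varphi(a)$. The number $\varphi(1)$ is the \textit{noncommutative volume constant}.

\subsection{Spin systems and the non-lattice condition}

Fix integers $q,m\geq2$. A \textit{spin system} consists of a set $V$ of $n$ sites and an operator $H=\sum_{X\subseteq V}\Phi(X)$ on $(\mathbb{C}^{q})^{\otimes V}$. Here $\Phi(X)$ is self-adjoint, is supported in $X$ and has norm at most $m$. The sets $X$ with $\Phi(X)\neq0$ have at most $m$ elements, and each site lies in at most $m$ of them. Two sites are adjacent if they lie in a common such set. The balls of the resulting graph distance satisfy $\lvert B(x,r)\rvert\leq m^{2r}$. For $\beta\in\mathbb{R}$ and $z\in\mathbb{C}$, put
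\[
Z=\Tr e^{-\beta H},\quad\rho=Z^{-1}e^{-\beta H},\quad\omega(a)=\Tr(\rho a),\quad\alpha_{z}(a)=e^{izH}ae^{-izH}.
\]

We always consider a sequence of spin systems with $n\to\infty$, and usually suppress the index $n$. Estimates are asserted for large $n$. The positive constants $c$ and $C$ are independent of $n$ and of the sites, and are locally uniform in $\beta$.

\begin{defn}\label{nonlattice}
Let $\delta_{x}(t)$ be the supremum of $\lVert\alpha_{t}(a)-a\rVert$ over all contractions $a$ supported at the site $x$. The sequence is \textit{non-lattice} if
\[
\liminf_{n\to\infty}\frac1n\sum_{x\in V}\delta_{x}(t)>0\qquad\text{for each real }t\neq0.
\]
\end{defn}

We use the Lieb--Robinson bound \cite{LR,NS} in the following form. If $a$ and $b$ are contractions supported in $X$ and $X'$, then for all $t\in\mathbb{R}$ and $R\geq1$,
\begin{equation}\label{LRbound}
\lVert[\alpha_{t}(a),b]\rVert\leq2\lvert X\rvert\sum_{k\geq\dist(X,X')}\frac{(2m^{3}\lvert t\rvert)^{k}}{k!}\leq2\lvert X\rvert\,R^{-\dist(X,X')}e^{2m^{3}R\lvert t\rvert}.
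\end{equation}

By the \textit{translation invariant case} we mean that of a translation invariant interaction of finite range on $\mathbb{Z}^{d}$, restricted to growing cubes with free or periodic boundary conditions. The average in Definition \ref{nonlattice} then converges to the corresponding quantity for the infinite volume dynamics \cite[Section 6.2]{BR}. So the sequence is non-lattice if and only if this dynamics is not periodic. For example, the XXZ model is non-lattice in every dimension, because a single reversed spin in the fully polarised state has continuous energy spectrum.

\begin{rmk}
The condition cannot be dropped. Suppose that the infinite volume dynamics has period $t\neq0$, and take periodic boundary conditions. By \eqref{LRbound}, $\delta_{x}(t)$ is exponentially small in the side of the cube. Averaging over the unitaries at each site in turn shows that $e^{itH}$ is within $\sum_{x}\delta_{x}(t)=o(1)$ of a scalar. Hence the whole spectrum of $H$ lies within $o(1)$ of an arithmetic progression.
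\end{rmk}

\subsection{Fields}

A \textit{field} is a family of operators $(A_{x})_{x\in V}$, given for each $n$ and uniformly bounded, with the following property. For every $R>1$ there is a $C$ such that, for all $r$, the operator $A_{x}$ is within $CR^{-r}$ of an operator supported in $B(x,r)$. A field is \textit{local} if $A_{x}$ is supported in $B(x,r)$ for some fixed $r$. Fields form a $*$-algebra, and if $A_{x}\geq c$ then $(A_{x}^{-1})$ is a field.

Let $b$ be a local field. Averaging \eqref{LRbound} over the unitaries supported outside a ball shows that $\alpha_{t}(b)$ is a field. So is $\int k(s)\alpha_{s}(b)\,ds$ whenever $\lvert k(s)\rvert\leq Ce^{-cs^{2}}$. Let $\gamma$ be the standard Gaussian density. For $w>0$ we call
\[
b^{w}=\int w^{-1}\gamma(s/w)\,\alpha_{s}(b)\,ds
\]
a \textit{smoothed local field}. We obtain $\alpha_{z}(b^{w})$ on replacing $\gamma(s/w)$ by $\gamma((s-z)/w)$. Thus $\alpha_{z}(b^{w})$ and its derivatives in $z$ are fields, with constants locally uniform in $z\in\mathbb{C}$.

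\section{Local and ratio limit theorems for quantum spin systems}\label{limits}

Throughout this section the sequence of spin systems is non-lattice.

\subsection{An integration by parts}\label{parts}

Put $\nabla_{t}=(\alpha_{t}-\mathrm{id})/t$ for $t\neq0$, and $\nabla_{0}=i[H,\cdot\,]$. We write $\lvert a\rvert^{2}=a^{*}a$.

\begin{lem}\label{moves}
For each $t_{0}\in\mathbb{R}$ there exist a bounded open interval $U\ni t_{0}$, sets $G\subseteq V$ with $\lvert G\rvert\geq cn$, and finitely many smoothed local fields $A^{\ell}$, such that
\[
Q_{x}(t):=\sum_{\ell}\lvert\nabla_{t}A^{\ell}_{x}\rvert^{2}\geq c\qquad(x\in G,\ t\in U).
\]
\end{lem}

\begin{proof}
Since $\delta_{x}\leq2$, Definition \ref{nonlattice} provides a set $G$ with $\lvert G\rvert\geq cn$ and contractions $a_{x}$ supported at $x$, such that the field $W_{x}=\nabla_{t_{0}}a_{x}$ satisfies $\lVert W_{x}\rVert\geq c$ on $G$. For $t_{0}=0$ we use here that $\lVert\alpha_{1}(a)-a\rVert\leq\lVert\nabla_{0}a\rVert$.

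Let $\tr$ be the normalised trace and let $x\in G$. The trace preserving conditional expectation of $W_{x}$ onto a ball of large fixed radius has norm at least $c/2$. It lies in a matrix algebra of bounded size. Hence $\tr\lvert W_{x}\rvert^{2}\geq c_{1}$ for a constant $c_{1}>0$.

Choose $r$ so that $\lvert W_{x}\rvert^{2}$ is within $c_{1}/4$ of an operator supported in $B(x,r)$. Let $u$ run through the generalised Pauli unitaries on this ball. Averaging the conjugations by $u$ sends each operator supported in the ball to its normalised trace. So the average of $\lvert W_{x}u\rvert^{2}$ is at least $c_{1}/2$. Since
\[
W_{x}u=\nabla_{t_{0}}(a_{x}u)-\alpha_{t_{0}}(a_{x})\nabla_{t_{0}}u,
\]
we have $\lvert W_{x}u\rvert^{2}\leq2\lvert\nabla_{t_{0}}(a_{x}u)\rvert^{2}+2\lvert\nabla_{t_{0}}u\rvert^{2}$. List the operators $u$ and $a_{x}u$ as $b^{\ell}_{x}$, padding with zeros. These are finitely many local fields, and $\sum_{\ell}\lvert\nabla_{t_{0}}b^{\ell}_{x}\rvert^{2}\geq c_{1}/4$ on $G$.

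For a local field $b$ we have $\nabla_{t}b=\int_{0}^{1}\alpha_{st}(\nabla_{0}b)\,ds$, and $\nabla_{0}^{2}b$ is bounded. Therefore $\lVert\nabla_{t}b^{w}_{x}-\nabla_{t_{0}}b_{x}\rVert\leq C(w+\lvert t-t_{0}\rvert)$. It suffices to take $A^{\ell}=(b^{\ell})^{w}$ with $w$ and $U$ small.
\end{proof}

Fix these data. For $x\in G$ and $t\in U$, put $F^{\ell}_{x}=Q_{x}(t)^{-1}(\nabla_{t}A^{\ell}_{x})^{*}$, so that $\sum_{\ell}F^{\ell}_{x}\nabla_{t}A^{\ell}_{x}=1$. Extended by zero outside $G$, the $F^{\ell}$ and their derivatives in $t$ are fields, uniformly on $U$.

Regard the operators on $(\mathbb{C}^{q})^{\otimes V}$ as a Hilbert space, with $\langle\xi,\xi'\rangle=\Tr(\xi^{*}\xi')$ and norm $\lVert\cdot\rVert_{2}$. On this space define
\[
S_{x}\xi=\sum_{\ell}F^{\ell}_{x}\bigl(\xi\,\alpha_{-i\beta/2}(A^{\ell}_{x})-A^{\ell}_{x}\xi\bigr),\qquad S=\frac{1}{\lvert G\rvert}\sum_{x\in G}S_{x}.
\]
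Since $\rho^{1/2}\alpha_{-i\beta/2}(A)=A\rho^{1/2}$, for every operator $W$ we have
\begin{equation}\label{derivation}
S_{x}(W\rho^{1/2})=\sum_{\ell}F^{\ell}_{x}\,[W,A^{\ell}_{x}]\,\rho^{1/2}.
\end{equation}
As $[e^{itH},A]=t(\nabla_{t}A)e^{itH}$, it follows that
\begin{equation}\label{eigen}
S_{x}\rho^{1/2}=0,\qquad S_{x}(e^{itH}\rho^{1/2})=t\,e^{itH}\rho^{1/2}.
\end{equation}

The operators $S_{x}$ and $S_{x}^{*}$ are built from left and right multiplications by fields. So they are uniformly bounded, and for every $R>1$,
\begin{equation}\label{commutators}
\lVert[S_{x},S_{y}]\rVert+\lVert[S_{x},S_{y}^{*}]\rVert\leq CR^{-\dist(x,y)},\qquad\lVert[S_{x},Y]\rVert\leq CR^{-\dist(x,X)}.
\end{equation}
Here $Y$ is any contraction supported in $X$, acting by left multiplication. Taking $R>m^{2}$ and summing, we obtain
\begin{equation}\label{normal}
\lVert[S,S^{*}]\rVert\leq C/n,\qquad\lVert[S,Y]\rVert\leq C\lvert X\rvert/n.
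\end{equation}
The derivatives of $S$ in $t$ have the same form as $S$, with $F^{\ell}$ replaced by its derivatives. Hence they too satisfy \eqref{normal}.

\subsection{The local limit theorem}

Call a sequence of sets $X\subseteq V$ \textit{thin} if, for some $\eta>0$, only $o(n)$ sites lie within distance $\eta\log n$ of $X$. Sets with at most $n^{1-\varepsilon}$ elements are thin. We regard $Y=1$ as supported in the empty set.

\begin{thm}\label{decay}
Let $X$ be thin, $T>0$ and $k\in\mathbb{N}$. Then, for all contractions $Y$ supported in $X$ and all $\lvert t\rvert\leq T$,
\[
\lvert\omega(Ye^{itH})\rvert\leq C(1+\lvert t\rvert\sqrt n)^{-k}.
\]
\end{thm}

\begin{proof}
By compactness we may assume that $t\in U$, with $U$ as in Lemma \ref{moves}. Delete from $G$ the $o(n)$ sites within distance $\eta\log n$ of $X$. By \eqref{commutators}, $\lVert[S,Y]\rVert$ is then smaller than any power of $1/n$. Thus \eqref{eigen} gives
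\[
t^{k}\omega(Ye^{itH})=\langle\rho^{1/2},YS^{k}(e^{itH}\rho^{1/2})\rangle=\langle S^{*k}\rho^{1/2},Ye^{itH}\rho^{1/2}\rangle+O(n^{-k}).
\]
It remains to show that $\lVert S^{*k}\rho^{1/2}\rVert_{2}^{2}\leq Cn^{-k}$. The left side is the average over $G^{2k}$ of
\begin{equation}\label{term}
\langle\rho^{1/2},S_{x_{1}}\cdots S_{x_{k}}S^{*}_{x_{k+1}}\cdots S^{*}_{x_{2k}}\rho^{1/2}\rangle.
\end{equation}
Let $r=\max_{j}\min_{j'\neq j}\dist(x_{j},x_{j'})$, and let $j$ attain the maximum. Move the $j$-th factor to the far right if $j\leq k$, and to the far left otherwise. The resulting expression vanishes by \eqref{eigen}. So \eqref{term} is $O(R^{-r})$ for every $R$, and is zero if $r=\infty$.

To count the tuples with a given finite $r$, join two indices when their sites are at distance at most $r$. This graph has no isolated vertices, and so has at most $k$ components. Choosing a rooted spanning forest, and then the sites one at a time, we find at most $Cn^{k}m^{4kr}$ tuples. For $R>m^{4k}$ the sum of all the terms \eqref{term} is therefore $O(n^{k})$, as required.
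\end{proof}

The characteristic function $\phi$ of a random variable of variance $v^{2}$ satisfies
\begin{equation}\label{charvar}
\lvert\phi(t)\rvert\geq1-t^{2}v^{2}/2.
\end{equation}
Taking for $t$ a large multiple of $n^{-1/2}$, we conclude that
\begin{equation}\label{variance}
\Var_{\omega}(H)\geq cn.
\end{equation}

By a \textit{test function} we mean a Borel function $g\colon\mathbb{R}\to\mathbb{R}$ which is continuous almost everywhere and satisfies $\lvert g(u)\rvert\leq Ce^{-c\lvert u\rvert}$. The next theorem says that, down to the unit scale, the energy has a density which varies only on the scale $\sqrt n$.

\begin{thm}\label{LLT}
Let $X$ be thin. For a contraction $Y$ supported in $X$, put
\[
p_{Y}(y)=\frac{1}{2\pi}\int_{\lvert\tau\rvert\leq\sqrt n}\omega(Ye^{i\tau H/\sqrt n})\,e^{-i\tau y}\,d\tau.
\]
Then $p_{Y}$ and each of its derivatives are bounded uniformly in $n$ and $Y$. For every test function $g$,
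\begin{equation}\label{local}
\sqrt n\;\omega\bigl(Yg(H-E)\bigr)=p_{Y}(E/\sqrt n)\int g(u)\,du+o(1),
\end{equation}
uniformly in $Y$ and in $E\in\mathbb{R}$. If $(H-e_{n})/\sqrt n$ converges in distribution for some numbers $e_{n}$, then the limit has a smooth density $p$. In that case \eqref{local} holds for $Y=1$ with $p((E-e_{n})/\sqrt n)$ in place of $p_{1}(E/\sqrt n)$.
\end{thm}

\begin{proof}
The bounds on $p_{Y}$ follow from Theorem \ref{decay}. Suppose first that $g$ is continuous and integrable, and that $\widehat g(t)=\int g(u)e^{-itu}\,du$ has compact support. The left side of \eqref{local} equals
\[
\frac{1}{2\pi}\int\widehat g(\tau/\sqrt n)\,\omega(Ye^{i\tau H/\sqrt n})\,e^{-i\tau E/\sqrt n}\,d\tau,
\]
and \eqref{local} follows from Theorem \ref{decay} by dominated convergence.

A test function lies between two such functions whose integrals differ by arbitrarily little. Indeed, let $g_{0}$ be such a function with $g_{0}(u)\geq(1+u^{2})^{-1}$. Bound the tails of $g$ by a small multiple of $g_{0}$, and enclose the rest between continuous functions of compact support. Convolving these with a narrow Schwartz kernel, whose Fourier transform has compact support, changes them by at most a small multiple of $g_{0}$. By linearity we may assume that $Y\geq0$. Then $g\mapsto\omega(Yg(H-E))$ is positive, because $\rho$ commutes with $H$. This proves \eqref{local}. The last assertion follows by Fourier inversion and dominated convergence.
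\end{proof}

\subsection{The ratio limit theorem}

Theorem \ref{LLT} gives no relative estimate for a shell whose Gibbs weight is $o(n^{-1/2})$. This includes all large deviations from the mean energy, and in particular the energies at which phases coexist. We now treat these.

\begin{defn}
A sequence of energies $E=E_{n}$ is \textit{$\beta$-admissible} if, for some $\Delta_{n}=o(n)$, the Gibbs probability of $\lvert H-E\rvert\leq\Delta_{n}$ is $e^{-o(n)}$.
\end{defn}

\begin{rmk}
Consider the translation invariant case. Let $e$ lie strictly between the least and the greatest energy density. Then every sequence $E=en+o(n)$ is $\beta$-admissible, where $\beta$ minimises $P(\beta)+\beta e$ and $P=\lim n^{-1}\log Z$. This is the classical equivalence of thermodynamic functions. To see it, tile by cubes of side $l$ and delete the terms joining different tiles. This moves the eigenvalues by $O(n/l)$ and $P(\beta)$ by $O(\lvert\beta\rvert/l)$. Now apply Cram\'er's theorem and let $l\to\infty$.
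\end{rmk}

For an interval $I$, let $N(E+I)$ be the number of eigenvalues of $H$ in $E+I$, counted with multiplicity. The \textit{microcanonical state} of this shell is
\[
\omega_{E,I}(a)=\Tr\bigl(a\,\one_{I}(H-E)\bigr)/N(E+I).
\]

\begin{thm}\label{ratio}
Let $E$ be $\beta$-admissible, and let $I$ and $J$ be bounded intervals of positive length. Then the following hold.
\begin{enumerate}
\item We have $N(E+I)=Ze^{\beta E+o(n)}$ and
\[
\lim_{n\to\infty}\frac{N(E+I)}{N(E+J)}=\frac{\int_{I}e^{\beta u}\,du}{\int_{J}e^{\beta u}\,du}.
\]
\item If $\lvert X\rvert=o(n)$, then $\omega_{E,I}(Y)-\omega_{E,J}(Y)\to0$, uniformly over the contractions $Y$ supported in $X$.
\item In the translation invariant case, with cubes exhausting $\mathbb{Z}^{d}$, every weak-$*$ limit point of $\omega_{E,I}$ is a KMS state at inverse temperature $\beta$.
\end{enumerate}
\end{thm}

For the proof we localise the integration by parts in energy. Put $K=H-E$, and let $\nu_{n}$ be the distribution of $K$ in the state $\omega$. For a bounded Lipschitz function $f\colon\mathbb{R}\to\mathbb{R}$, set
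\[
\Psi=f(K)\rho^{1/2},\qquad\cE(f)=\int\sup_{v\in\mathbb{R}}\,\lvert f(u+v)-f(u)\rvert^{2}e^{-2\lvert v\rvert}\,d\nu_{n}(u).
\]
For a smoothed local field $A=b^{w}$, for $j\leq2$ and for bounded $z$, we have
\begin{equation}\label{energy}
\bigl\lVert[f(K),\partial_{z}^{j}\alpha_{z}(A_{x})]\,\rho^{1/2}\bigr\rVert_{2}^{2}\leq C\,\cE(f).
\end{equation}
To check this, work in an eigenbasis of $K$. The entry of the commutator from an eigenvalue $u$ to an eigenvalue $u+v$ is the corresponding entry of $b_{x}$ multiplied by
\[
(f(u+v)-f(u))\,(iv)^{j}e^{izv-w^{2}v^{2}/2}.
\]
Each column of $b_{x}$ has length at most $\lVert b_{x}\rVert$, and \eqref{energy} follows.

\begin{lem}\label{localised}
Let $U$ be as in Lemma \ref{moves}, and let $Y$ be a contraction supported in $X$. For $t\in U$,
\[
t\,\omega\bigl(Yf(K)^{2}e^{itK}\bigr)=\Tr(\zeta_{t}\Psi e^{itK})+O\bigl(n^{-1}\lvert X\rvert\,\lVert\Psi\rVert_{2}^{2}\bigr),
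\]
where $\lVert\partial_{t}^{j}\zeta_{t}\rVert_{2}^{2}\leq C(\cE(f)+n^{-1}\lVert\Psi\rVert_{2}^{2})$ for $j\leq2$. The constants do not depend on $f$ or $E$.
\end{lem}

\begin{proof}
We have $[f(K)e^{itK},A]=\bigl([f(K),\alpha_{t}(A)]+t(\nabla_{t}A)f(K)\bigr)e^{itK}$. So \eqref{derivation} gives
\[
S(\Psi e^{itK})=t\Psi e^{itK}+\eta_{t}e^{itK},\qquad\eta_{t}=\frac{1}{\lvert G\rvert}\sum_{x,\ell}F^{\ell}_{x}\,[f(K),\alpha_{t}(A^{\ell}_{x})]\,\rho^{1/2}.
\]
Apply the functional $\langle\Psi,Y\,\cdot\,\rangle$ and commute $Y$ with $S$, using \eqref{normal}. This yields the formula with $\zeta_{t}=(S^{*}\Psi)^{*}Y-Y\eta_{t}$. By \eqref{derivation} and \eqref{energy}, the vectors $\eta_{t}$ and $S\Psi$ and their first two derivatives have squared norm at most $C\cE(f)$. By \eqref{normal},
\[
\lVert S^{*}\Psi\rVert_{2}^{2}\leq\lVert S\Psi\rVert_{2}^{2}+Cn^{-1}\lVert\Psi\rVert_{2}^{2},
\]
and likewise for the derivatives of $S$.
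\end{proof}

Put $\mu_{n}=\int e^{-\lvert u\rvert}\,d\nu_{n}(u)$. Admissibility implies that $\mu_{n}=e^{-o(n)}$. The next lemma shows that an admissible energy cannot lie in a hole of the spectrum.

\begin{lem}\label{growth}
If $E$ is $\beta$-admissible, then there is a $C$ such that, for all $0<\lambda\leq1$,
\[
\limsup_{n\to\infty}\;\mu_{n}^{-1}\int e^{-\lambda\lvert u\rvert}\,d\nu_{n}(u)\leq C\lambda^{-2}.
\]
\end{lem}

\begin{proof}
Let $\phi$ be the characteristic function, and $v^{2}$ the variance, of the probability measure proportional to $f^{2}\nu_{n}$. Put $\kappa=\cE(f)/\lVert\Psi\rVert_{2}^{2}+1/n$. Lemma \ref{localised}, with $t_{0}=0$ and $Y=1$, gives $\lvert t\phi(t)\rvert\leq C\sqrt\kappa$ on $U$. If $t=2C\sqrt\kappa$ lies in $U$, then \eqref{charvar} gives $v^{2}\geq t^{-2}$. Otherwise $\kappa$ is bounded below. In either case,
\begin{equation}\label{uncertainty}
1+v^{2}\geq c/\kappa.
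\end{equation}

Now take $f(u)=\min\{1,\max\{u,0\}\}$, and for $0\leq\lambda\leq1$ let
\[
y(\lambda)=\log\Bigl(\mu_{n}^{-1}\int f(u)^{2}e^{-\lambda u}\,d\nu_{n}(u)\Bigr).
\]
We seek an upper bound for $y$, so we may assume that the integral is not zero. Then $y$ is decreasing and $y(0)\leq o(n)$.

The measure $e^{-\lambda u}\nu_{n}$ is proportional to the distribution of $K$ at inverse temperature $\beta+\lambda$. We apply \eqref{uncertainty} at that temperature. The variance is $y''(\lambda)$. The integrand defining $\cE(f)$ is at most $Ce^{-2\lvert u\rvert}$, so that $\kappa\leq Ce^{-y(\lambda)}+1/n$. Hence, for a constant $c_{0}>0$,
\begin{equation}\label{ode}
1+y''\geq c_{0}\min\{e^{y},n\}\qquad\text{on }[0,1].
\end{equation}

Fix $\lambda>0$, and suppose that $a:=e^{y(\lambda)}>4\pi^{2}/(c_{0}\lambda^{2})$ for some large $n$. The function $z(s)=y(\lambda-s)$ is increasing on $[0,\lambda]$. By \eqref{ode} it satisfies $z''\geq\frac12c_{0}\min\{e^{z},n\}$ there. As long as $z\leq\log n$, multiplying by $z'$ and integrating gives $(z')^{2}\geq c_{0}(e^{z}-a)$. This can last for a time of at most
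\[
\int_{\log a}^{\infty}\frac{dz}{\sqrt{c_{0}(e^{z}-a)}}=\frac{\pi}{\sqrt{c_{0}a}}<\frac{\lambda}{2}.
\]
Consequently $z''\geq c_{0}n/2$ on $[\lambda/2,\lambda]$, and so $y(0)=z(\lambda)\geq c_{0}\lambda^{2}n/16$. This contradicts $y(0)\leq o(n)$.

We have thus bounded the contribution of $u\geq1$. That of $u\leq-1$ is bounded in the same way, using $f(-u)$ and $\beta-\lambda$. The contribution of $[-1,1]$ is at most $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratio}]
Let $0\leq Y\leq1$ be a sequence of operators supported in sets of $o(n)$ sites. Put $\nu_{n}^{Y}(B)=\omega(Y\one_{B}(K))$, so that $0\leq\nu_{n}^{Y}\leq\nu_{n}$. By Lemma \ref{growth}, every subsequence has a further subsequence along which $\nu_{n}/\mu_{n}$ and $\nu_{n}^{Y}/\mu_{n}$ converge to Radon measures $\nu$ and $\nu^{Y}\leq\nu$. The convergence holds against all continuous functions which decay exponentially. Moreover,
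\begin{equation}\label{quadratic}
\int e^{-\lvert u\rvert}\,d\nu=1,\qquad\nu([-r,r])\leq Cr^{2}\quad(r\geq1).
\end{equation}
We claim that $\nu^{Y}$ is a multiple of Lebesgue measure.

For $L\geq2$, let $f_{L}(u)$ equal $1$ for $\lvert u\rvert\leq L$, equal $0$ for $\lvert u\rvert\geq L^{2}$, and equal $2-\log\lvert u\rvert/\log L$ in between. Then
\[
\lvert f_{L}(u+v)-f_{L}(u)\rvert\leq\frac{2\lvert v\rvert(1+\lvert v\rvert)}{(1+\lvert u\rvert)\log L},
\]
and the left side vanishes unless $\lvert v\rvert\geq\lvert u\rvert-L^{2}$. Summing over dyadic intervals and using \eqref{quadratic}, we obtain along the subsequence
\begin{equation}\label{parabolic}
\limsup_{n\to\infty}\frac{\cE(f_{L})}{\mu_{n}}\leq\frac{C}{(\log L)^{2}}\int\frac{\min\{1,e^{L^{2}-\lvert u\rvert}\}}{1+u^{2}}\,d\nu(u)\leq\frac{C}{\log L}.
\end{equation}

Let $\psi\in C_{c}^{\infty}(U)$, with $U$ as in Lemma \ref{moves}, and put $g(u)=\int t\psi(t)e^{itu}\,dt$. Apply Lemma \ref{localised} to $f_{L}$, multiply by $\psi(t)$ and integrate. Since $e^{itK}=(1-\partial_{t}^{2})(1+K^{2})^{-1}e^{itK}$, two integrations by parts give
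\[
\int gf_{L}^{2}\,d\nu_{n}^{Y}=\int\Tr\Bigl((1-\partial_{t}^{2})(\psi(t)\zeta_{t})\;\Psi(1+K^{2})^{-1}e^{itK}\Bigr)dt+o(\mu_{n}).
\]
Apply the Cauchy--Schwarz inequality, divide by $\mu_{n}$ and let $n\to\infty$. Since $\lVert\Psi\rVert_{2}^{2}=O(\mu_{n})$ for fixed $L$, it follows from \eqref{parabolic} that
\[
\Bigl\lvert\int gf_{L}^{2}\,d\nu^{Y}\Bigr\rvert^{2}\leq\frac{C}{\log L}\int\frac{d\nu(u)}{(1+u^{2})^{2}}.
\]
The last integral is finite by \eqref{quadratic}. Letting $L\to\infty$ gives $\int g\,d\nu^{Y}=0$. The intervals $U$ cover $\mathbb{R}$, so the tempered distribution $\nu^{Y}$ satisfies $t\,\widehat{\nu^{Y}}=0$. Its derivative therefore vanishes, which proves the claim.

For $Y=1$ the normalisation in \eqref{quadratic} shows that $\nu_{n}/\mu_{n}\to\frac12du$ along the whole sequence. Part (1) follows, because
\[
N(E+I)=Ze^{\beta E}\int_{I}e^{\beta u}\,d\nu_{n}(u).
\]
If $\nu^{Y}=\frac12\vartheta\,du$, then along the subsequence $\omega(Yg(K))/\omega(g(K))\to\vartheta$ for every test function $g\geq0$ of positive integral. The choices $g=e^{\beta u}\one_{I}$ and $g=e^{\beta u}\one_{J}$ give part (2).

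For part (3), the choice $g=f_{L}^{2}$ shows that $\omega_{E,I}$ and the state with density $\Psi^{2}/\lVert\Psi\rVert_{2}^{2}$ agree asymptotically on local operators, for each fixed $L$. Let $a$ and $b$ be local operators, and let $A=a^{w}$. We have
\[
\Psi\alpha_{z}(A)-\alpha_{z+i\beta/2}(A)\Psi=[f_{L}(K),\alpha_{z+i\beta/2}(A)]\,\rho^{1/2}.
\]
Two applications of \eqref{energy} therefore give
\[
\bigl\lvert\Tr(\Psi^{2}Ab)-\Tr(\Psi^{2}b\,\alpha_{i\beta}(A))\bigr\rvert\leq C\,\cE(f_{L})^{1/2}\lVert\Psi\rVert_{2}.
\]
The operators $A$ and $\alpha_{i\beta}(A)$ converge in norm to their infinite volume counterparts. Divide by $\lVert\Psi\rVert_{2}^{2}$, let $n\to\infty$ and then let $L\to\infty$. By \eqref{parabolic}, each limit point $\varphi$ satisfies $\varphi(a^{w}b)=\varphi(b\,\alpha_{i\beta}(a^{w}))$. By continuity this holds for all quasi-local $a$ and $b$, which is the KMS condition.
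\end{proof}

\subsection{Equivalence of ensembles}

Now let $V$ be a cube in $\mathbb{Z}^{d}$, and let the terms of $H$ have diameter at most $m$. In this subsection distances refer to $\mathbb{Z}^{d}$. We say that $\omega$ is \textit{clustering} if
\begin{equation}\label{clustering}
\lvert\omega(YY')-\omega(Y)\omega(Y')\rvert\leq C\lvert X\rvert\lvert X'\rvert e^{-c\dist(X,X')}
\end{equation}
for all contractions $Y$ and $Y'$ supported in $X$ and $X'$. This holds above a temperature which depends only on $d$ and $m$ \cite{Kl}.

\begin{thm}\label{ensembles}
Let $\omega$ be clustering and put $v^{2}=\Var_{\omega}(H)$. Suppose that only $o(n)$ sites lie within distance $(\log n)^{2}$ of $X$, as is the case for any box with $o(n)$ sites. Then $v^{2}\asymp n$, and for every test function $g$,
\begin{equation}\label{gaussian}
v\;\omega\bigl(Yg(H-E)\bigr)=\omega(Y)\,\gamma\Bigl(\frac{E-\omega(H)}{v}\Bigr)\int g(u)\,du+o(1),
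\end{equation}
uniformly in $E$ and in the contractions $Y$ supported in $X$. If $E=\omega(H)+O(\sqrt n)$ and $I$ is a bounded interval of positive length, then the restriction of $\omega_{E,I}-\omega$ to $X$ tends to zero in norm.
\end{thm}

\begin{proof}
We use Bernstein's method of blocks. We may assume that every term of $H$ has mean zero. By \eqref{clustering}, a sum of $M$ of the terms has variance at most $CM$. Together with \eqref{variance}, this gives $v^{2}\asymp n$.

Tile $\mathbb{Z}^{d}$ by cubes $B$ of side $\lfloor(\log n)^{3}\rfloor$. Let $H_{B}$ be the sum of the terms in $B$ which are further than $(\log n)^{2}$ from $X$ and from the other tiles. Put $H''=\sum_{B}H_{B}$. Then $H'=H-H''$ has $o(n)$ terms, and hence has variance $o(n)$. Since $\rho$ commutes with $H$, Duhamel's formula gives
\[
\lVert(e^{itH}-e^{itH''})\rho^{1/2}\rVert_{2}\leq\lvert t\rvert\,\lVert H'\rho^{1/2}\rVert_{2}=o(\lvert t\rvert\sqrt n).
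\]
Let $t=\tau/\sqrt n$ with $\tau$ bounded. Repeated use of \eqref{clustering} shows that
\[
\omega(Ye^{itH})=\omega(Y)\prod_{B}\omega(e^{itH_{B}})+o(1)=\omega(Y)\,e^{-\tau^{2}v^{2}/2n}+o(1).
\]
The second equality holds because $\lvert t\rvert\max_{B}\lVert H_{B}\rVert\to0$ and $\sum_{B}\omega(H_{B}^{2})=v^{2}+o(n)$. Insert this into the definition of $p_{Y}$, using Theorem \ref{decay} for domination. Theorem \ref{LLT} then gives \eqref{gaussian}. For the last assertion, take $g=e^{\beta u}\one_{I}$ and divide \eqref{gaussian} by the same formula with $Y=1$.
\end{proof}

\section{Representing quantum Gibbs states by twisted spectral triples}\label{triples}

Fix $\beta>0$ and a translation invariant interaction of finite range on $\mathbb{Z}$ whose dynamics is not periodic. Let $H_{n}$, $Z_{n}$, $\rho_{n}$ and $\omega_{n}$ refer to $V=\{1,\dots,n\}$ with free boundary conditions. Put $\cA_{n}=M_{q}(\mathbb{C})^{\otimes n}$, and let $\cA$ be the AF algebra $\overline{\bigcup_{n}\cA_{n}}$. We need the following facts.

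\begin{thm}[Araki \cite{Ar}; see \cite{BCP} for the finite volume statements]\label{araki}\
\begin{enumerate}
\item For bounded $z\in\mathbb{C}$ and $R>1$, there is a $C$ with the following property. For $a\in\cA_{l}$ the limit $\alpha_{z}(a)=\lim_{n}e^{izH_{n}}ae^{-izH_{n}}$ exists, and for $n\geq l$,
\[
\lVert\alpha_{z}(a)\rVert\leq C^{l}\lVert a\rVert,\qquad\lVert\alpha_{z}(a)-e^{izH_{n}}ae^{-izH_{n}}\rVert\leq C^{l}R^{-n}\lVert a\rVert.
\]
\item The states $\omega_{n}$ satisfy \eqref{clustering} whenever $X$ lies to the left of $X'$.
\item The states $\omega_{n}$ converge to a state $\omega_{\infty}$ of $\cA$, the Gibbs state. On an interval of fixed length at distance $r$ from the ends, $\omega_{n}$ is within $O(e^{-cr})$ of the translation invariant Gibbs state of the two-sided chain.
\end{enumerate}
\end{thm}

For $Y$ in a fixed $\cA_{l}$, the proof of Theorem \ref{ensembles} uses only the form of clustering in (2). So \eqref{gaussian} is available for such $Y$.

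Put $K_{n}=-\log\rho_{n}=\beta H_{n}+\log Z_{n}$, and let $h=\lim_{n}\omega_{n}(K_{n})/n$ be the mean entropy. The sequence $\log Z_{n}$ is additive up to a bounded error. Hence (2), (3) and \eqref{variance} give
\begin{equation}\label{moments}
\omega_{n}(K_{n})=nh+O(1),\qquad\lim_{n\to\infty}n^{-1}\Var_{\omega_{n}}(K_{n})=v_{0}^{2}>0.
\end{equation}
We also have
\begin{equation}\label{small}
\lVert\rho_{n}\rVert\leq e^{-cn},
\end{equation}
and in particular $h>0$. Indeed, as a function of $\beta>0$, the quantity $-\log\lVert\rho_{n}\rVert$ is non-negative and decreasing. By \eqref{variance}, its second derivative is at least $cn$ on $[\beta,\beta+1]$.

\subsection{The Dirac operator}

Let $\cH$ be the $L^{2}$-space of the uniform Bernoulli measure on $\{1,\dots,q\}^{\mathbb{N}}$. Let $\cH_{n}\cong(\mathbb{C}^{q})^{\otimes n}$ be the subspace of functions of the first $n$ coordinates. The algebra $\cA$ acts on $\cH$, with $\cA_{n}$ acting on the first $n$ factors. The Haar functions of generation $n$ span
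\[
\mathcal{W}_{n}=\cH_{n+1}\ominus\cH_{n}\cong\cH_{n}\otimes\mathbb{C}^{q-1}.
\]
We define
\[
D=1_{\cH_{1}}\oplus\bigoplus_{n\geq1}(q-1)\,\rho_{n}^{-1}\otimes1_{\mathbb{C}^{q-1}}.
\]
For a classical interaction, $\rho_{n}$ is diagonal and its entries are comparable to the Gibbs measures of the cylinder sets. So $D$ is the analogue of the Dirac operator in \cite{KS}.

Let $\cA^{\infty}$ be the $*$-algebra of all sums $\sum_{l}a_{l}$ with $a_{l}\in\cA_{l}$ and $\lVert a_{l}\rVert=O(R^{-l})$ for every $R$. By Theorem \ref{araki}(1), it consists of entire elements and is invariant under every $\alpha_{z}$. Hence $\sigma=\alpha_{-i\beta}$ is an automorphism of $\cA^{\infty}$, and $\sigma(a^{*})=\sigma^{-1}(a)^{*}$.

\begin{thm}
The triple $(\cA^{\infty},\cH,D)$, with the automorphism $\sigma$, is a twisted spectral triple.
\end{thm}

\begin{proof}
The resolvent is compact by \eqref{small}. Let $a\in\cA_{l}$. It preserves $\cH_{l}$, and also $\mathcal{W}_{n}$ for $n\geq l$. Since $\lVert\rho_{n}^{-1}\rVert\leq C^{n}$, the operator $Da-\sigma(a)D$ has norm at most $C^{l}\lVert a\rVert$ on $\cH_{l}$. On $\mathcal{W}_{n}$ it equals $(\rho_{n}^{-1}a\rho_{n}-\sigma(a))D$. We sum over $n\geq l$, using Theorem \ref{araki}(1) with $R$ large, and obtain
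\[
\lVert Da-\sigma(a)D\rVert\leq C^{l}\lVert a\rVert
\]
on the core $\bigcup_{n}\cH_{n}$. These bounds are summable along the series defining an element of $\cA^{\infty}$. As $D$ is closed, such an element preserves the domain of $D$ and has a bounded twisted commutator.
\end{proof}

\subsection{The Weyl law and the noncommutative integral}

\begin{thm}\label{weyl}
For every $a\in\cA$,
\[
\lim_{\lambda\to\infty}\lambda^{-1}\Tr\bigl(a\,\one_{[0,\lambda]}(D)\bigr)=\frac{\omega_{\infty}(a)}{h}.
\]
Hence the triple has metric dimension one, the noncommutative integral of $a$ is $\omega_{\infty}(a)/h$, and the noncommutative volume constant is $1/h$.
\end{thm}

\begin{proof}
By density it suffices to consider a contraction $a\in\cA_{l}$. Write $\lambda=(q-1)e^{\theta}$ and $g(u)=e^{u}\one_{(-\infty,0]}(u)$. Then
\begin{equation}\label{renewal}
\lambda^{-1}\Tr\bigl(a\,\one_{[0,\lambda]}(D)\bigr)=\sum_{n\geq l}\omega_{n}\bigl(a\,g(K_{n}-\theta)\bigr)+o(1).
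\end{equation}
Each term tends to zero as $\theta\to\infty$. By \eqref{small}, only the terms with $n\leq C\theta$ contribute.

Fix $M>0$, and consider first those $n$ with $\lvert\theta-nh\rvert\leq M\sqrt\theta$. By \eqref{gaussian} and \eqref{moments}, the $n$-th term equals
\[
\frac{\omega_{\infty}(a)}{v_{0}\sqrt n}\,\gamma\Bigl(\frac{\theta-nh}{v_{0}\sqrt n}\Bigr)+o(\theta^{-1/2}),
\]
uniformly in this range. These terms form a Riemann sum, which tends to $\omega_{\infty}(a)/h$ as first $\theta\to\infty$ and then $M\to\infty$.

For the other terms, choose a Schwartz function $g_{+}\geq g$ whose Fourier transform has compact support. One may take a multiple of the convolution of $e^{-\lvert u\rvert}$ with a non-negative function of this kind. Put
\[
p(y)=\sqrt n\;\omega_{n}\bigl(g_{+}(K_{n}-nh-y\sqrt n)\bigr)\geq0.
\]
By Theorem \ref{decay} and Fourier inversion, $p$ and $p''$ are bounded uniformly in $n$. By \eqref{moments}, $\int(1+y^{2})p(y)\,dy\leq C$. For $c$ small and $0\leq s\leq c\sqrt{p(y)}\leq1$, we have $p(y+s)+p(y-s)\geq p(y)$. Therefore
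\[
c\,p(y)^{3/2}\leq\int_{y-1}^{y+1}p\leq Cy^{-2},
\]
and so $p(y)\leq C\lvert y\rvert^{-4/3}$. Taking $y=(\theta-nh)/\sqrt n$, we see that the $n$-th term of \eqref{renewal} has modulus at most $Cn^{1/6}\lvert\theta-nh\rvert^{-4/3}$. The sum of these bounds over $n\leq C\theta$ with $\lvert\theta-nh\rvert>M\sqrt\theta$ is $O(M^{-1/3})$. Letting $M\to\infty$ completes the proof.
\end{proof}

\end{document}
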